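\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[UKenglish]{babel}

\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathrm{W}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{definition}{Definition}
\newcommand{\factname}{}
\newtheorem*{namedfact}{\factname}
\newenvironment{fact}[2]{\renewcommand{\factname}{#1}\begin{namedfact}[{#2}]}{\end{namedfact}}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem{step}{Step}[subsection]
\renewcommand{\thestep}{\arabic{step}}
\newenvironment{proofstep}{\begin{proof}[Proof of Step \thestep]}{\end{proof}}

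\title{Frobenius Takes All}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every definable automorphism of a field of finite Morley rank is a power of the Frobenius map, which answers a question of Macintyre. In positive characteristic, we deduce that connected, perfect, definably linear groups are Zariski closed, and we reduce the algebraicity of modules of any rank for perfect groups to the Cherlin--Zilber Conjecture.
\end{abstract}

\section{The Results and their Context}

\subsection{The context}

This article is about fields of finite Morley rank and the modules built on them. Morley rank is an abstract dimension on definable sets, and \cite{BN} is the standard introduction to groups which carry one. The guiding problem is the Cherlin--Zilber Conjecture, by which an infinite simple group of finite Morley rank should be algebraic over an algebraically closed field. Its counterpart for representations asks whether a definable action of a connected group $G$ on an abelian group $V$ comes from algebraic geometry; see the survey \cite{BD19}. Borovik and Deloro \cite{BD16} proved this, up to scalars, for non-soluble $G$ and irreducible $V$ of rank $3$. Their one possible exception was later removed by Fr\'econ \cite{Fr}.

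In higher rank there are two obstacles. One is the Cherlin--Zilber Conjecture itself. The other would survive a proof of the conjecture, and it appears already in rank $4$. If $\sigma$ is a definable automorphism of a field $\K$ of finite Morley rank and characteristic $p$, then $\SL_2(\K)$ acts definably on $\K^2\otimes\K^2$ by $g\otimes\sigma(g)$. The image is Zariski closed only if $\sigma$ is an integer power of the Frobenius map $\varphi\colon x\mapsto x^p$.

\begin{fact}{Macintyre's Question}{\cite[Question B35]{BN}}
Can $(\K;+,\cdot,\sigma)$ have finite Morley rank, where $\K$ is algebraically closed of characteristic $p$ and $\sigma$ is an automorphism other than the $\varphi^k$, $k\in\Z$?
\end{fact}

Borovik \cite{Bo} counts this among the oldest problems of the subject. After Hrushovski's construction of strongly minimal expansions of fields \cite{Hr92}, the search for such a $\sigma$ was also one of the starting points of the model theory of difference fields \cite{Ch}. It was known that $\sigma$ would have a finite fixed field \cite{Hr89}, that one may take $\K=\overline{\F}_p$ \cite{Wa}, and that a comeagre set of automorphisms of $\overline{\F}_p$ yields no example \cite[\S14.3]{Hr04}.

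The best general results on representations stop at this question. Poizat \cite{Po01} described simple definable linear groups up to definable field automorphisms, and Mustafin \cite{Mu} extended his analysis. Borovik \cite{Bo}, proving a conjecture of Deloro, showed that irreducible modules for simple algebraic groups are tensor products of rational modules twisted by such automorphisms. He left open whether the acting group is Zariski closed.

\subsection{The results}

The answer to Macintyre's Question is no.

\begin{theorem}\label{t:field}
Let $\K$ be an infinite field of characteristic $p>0$, definable in a structure of finite Morley rank or, more generally, in a superstable structure. Then every definable automorphism of $\K$ is $\varphi^k$ for some $k\in\Z$.
\end{theorem}

In characteristic $0$ the identity is known to be the only definable automorphism \cite{Hr89}. We shall in fact show that any automorphism which is not a power of $\varphi$ on $\overline{\F}_p$ produces the independence property (Proposition \ref{p:IP}).

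The other three theorems take place in a structure of finite Morley rank.

\begin{theorem}\label{t:linear}
Let $\K$ be an infinite definable field of characteristic $p>0$. A connected, perfect, linear algebraic group over $\K$ has no proper, definable, Zariski-dense subgroup. In particular every definable, connected, perfect subgroup of $\GL_n(\K)$ is Zariski closed.
\end{theorem}

Perfectness is needed, since $\K_+$ can have infinite, proper, definable subgroups \cite{BMZ}. Next comes the analogue of \cite{BD16} in all ranks.

\begin{theorem}\label{t:irreducible}
Let $G$ be a connected, non-soluble group acting definably and faithfully on an abelian group $V$ of prime exponent $p$. Suppose that $V$ is $G$-minimal and $C_V(G)=0$. Then:
\begin{itemize}
\item either $V\simeq\K^n$ for a definable field $\K$, and $G=G'\ast Z(G)$, where $Z(G)$ consists of scalars and $G'$ is a Zariski-closed, semisimple, irreducible subgroup of $\SL_n(\K)$;
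\item or $R^\circ(G)=1$, and every component of $G$ is, modulo its centre, a counterexample to the Cherlin--Zilber Conjecture.
\end{itemize}
\end{theorem}

The group $C_V(G)$ is finite in any case, and can be factored out. Finally we drop irreducibility.

\begin{theorem}\label{t:modules}
Let $G$ be a connected, perfect group such that $G/R(G)$ is a direct product of simple algebraic groups. Let $G$ act definably and faithfully on an abelian group $V$ of exponent a power of $p$, with $[V,G]=V$ and $C_V(G)=0$. Then the pair $(G,V)$ is definably isomorphic to a finite direct product of pairs $(G_i,V_i)$, where $V_i\rtimes G_i$ is a semidirect product of linear algebraic groups over a definable field $\K_i$.
\end{theorem}

The hypothesis on $G/R(G)$ would follow from the Cherlin--Zilber Conjecture. It holds when $G$ is a semisimple algebraic group, and to our knowledge the theorem is new even for $\SL_2(\K)$. Some condition on trivial submodules and quotients is unavoidable, as any abelian group can be added to $V$ with trivial action.

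\subsection{Further questions}

We do not address the second case of Theorem \ref{t:irreducible}. Nor does our method decide whether $\K^\times$ can have an infinite, proper, definable subgroup in characteristic $p$, which is why $Z(G)$ is not identified. On suitable finite subfields an automorphism is a polynomial of relatively small degree, and we know no such description of a multiplicative subgroup. A more accessible problem may be to allow nilpotent $V$ in Theorem \ref{t:modules}.

\subsection{Prerequisites}

\emph{Definable} means interpretable with parameters, and \emph{constructible} means definable in the pure field. We write $\Omega=\overline{\F}_p$, and $R(G)$ for the soluble radical. We freely use the descending chain condition, generic sets, Zilber's Indecomposability Theorem, socles and components, for which see \cite{BN}. From algebraic group theory, recall that constructible subgroups are closed, and that a constructible homomorphism of affine groups becomes a morphism when followed by a power of $\varphi$.

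Theorem \ref{t:field} needs two results.

\begin{fact}{Weil's Bound}{\cite[Chapter 5]{St}}
A function field of genus $g$ with full constant field $\F_q$ has at least $q+1-2g\sqrt q$ places of degree $1$.
\end{fact}

\begin{fact}{Fixed Field Theorem}{\cite{CS,Hr89}}
An infinite superstable field is algebraically closed, and a definable automorphism of it with infinite fixed field is the identity.
\end{fact}

In finite Morley rank the second claim is immediate, since an infinite division ring is then an algebraically closed field with no infinite, proper, definable subfield \cite[Chapter 8]{BN}.

The remaining facts concern structures of finite Morley rank. A \emph{decent torus} is a definable, divisible, abelian group which is the definable hull of its torsion.

\begin{fact}{Wagner's Torus Theorem}{\cite{Wa}}
If $\K$ is an infinite field of characteristic $p$, then $\K^\times$ is a decent torus.
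\end{fact}

\begin{fact}{Poizat's Theorem}{\cite[Th\'eor\`eme 2]{Po01}}
If $\K$ has characteristic $p$, then a simple definable subgroup of $\GL_n(\K)$ is definable in the pure field $\K$ expanded by finitely many definable field automorphisms.
\end{fact}

A \emph{$G$-module} is a definable abelian group, not necessarily connected, with a definable left action of $G$. We call it \emph{irreducible} if the action is non-trivial and there is no proper, non-zero, definable submodule. If $G$ is connected and acts non-trivially on a $G$-minimal module $X$, then $X/C_X(G)$ is irreducible. Hence every module for a connected group has a finite definable series whose factors are trivial or irreducible.

\begin{fact}{Linearisation Theorems}{\cite[Theorem 9.5]{BN}, \cite[Theorem 4]{Bo}}
Let $G$ be connected and $V$ be a faithful, irreducible $G$-module of exponent $p$. Suppose that $R^\circ(G)\neq1$, or that $G$ is a quasi-simple algebraic group in characteristic $p$. Then $V$ is definably a finite-dimensional vector space over a definable field, and $G$ acts linearly.
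\end{fact}

\begin{fact}{Algebraic Components}{\cite{AC}, \cite[Chapter 4]{Po87}, \cite[Theorem 8.4]{BN}}
Let $L$ be an infinite, definable, quasi-simple group with $L/Z(L)$ algebraic. Then $L$ is definably isomorphic to an algebraic group over a definable field, and this field is unique up to definable isomorphism. If $L$ is normal in a connected group $G$, then $G=L\cdot C_G(L)$.
\end{fact}

\subsection{Two Easy Generalities}

\begin{lemma}\label{l:lift}
Let $G$ have finite Morley rank and $N$ be a definable, normal, nilpotent subgroup of exponent a power of $p$.
\begin{enumerate}
\item[(i)] Any decent torus $T\leq G/N$ without $p$-torsion is the isomorphic image of a definable subgroup of $G$.
\item[(ii)] If $\Theta\leq G$ is a decent torus without $p$-torsion, then $C_G(\Theta)$ covers $C_{G/N}(\Theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Schur--Zassenhaus argument, an extension of $N$ by a finite $p'$-group splits, and the complements are conjugate.

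(i) The torsion of $T$ is an increasing union of finite $p'$-groups, so it lifts isomorphically to $G$. The definable hull $\Theta$ of a lift is divisible, abelian, and covers $T$. Its $p$-primary torsion is divisible and lies in $N$, so it is trivial. Hence $\Theta\cap N=1$.

(ii) Take a finite $F\leq\Theta$ with $C_G(F)=C_G(\Theta)$. If $g$ centralises $\Theta$ modulo $N$, then $F^g$ is a complement to $N$ in $NF$. So some element of $gN$ normalises $F$. It centralises $F$ because $F\cap N=1$.
\end{proof}

\begin{lemma}\label{l:digits}
Let $q=p^n$.
\begin{enumerate}
\item[(i)] A non-empty sum of fewer than $n$ powers of $p$ is not divisible by $q-1$.
\item[(ii)] Let $0<a,b<q$. If $\pm(b-ap^j)$ is congruent modulo $q-1$ to a sum of at most $c$ powers of $p$, then $j$ is congruent modulo $n$ to an integer of absolute value at most $a+b+c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a sum of $s\geq1$ powers of $p$, with exponents read modulo $n$. Whenever $p$ terms equal $p^i$, replace them by one term $p^{i+1}$. After fewer than $s$ moves we reach the base $p$ expansion of the representative of the sum in $\{1,\dots,q-1\}$. Since $q-1$ has $n$ non-zero digits, (i) follows.

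For (ii) with the sign $+$, write $b$ as a sum of at most $a+c$ powers, one of which is $p^j$. During the moves this term advances by fewer than $a+c$ places, and it ends in a non-zero digit of $b$, hence in a place less than $b$. For the sign $-$, multiply by $p^{-j}$ and exchange $a$ and $b$.
\end{proof}

\section{The Proofs}

The theorems are proved in order. The argument of \S\ref{s:field} takes place inside finite fields. In \S\ref{s:linear} and \S\ref{s:irreducible} we combine its conclusion with the work of Poizat and Borovik. Extensions of modules require a separate method, developed in \S\ref{s:modules}.

\subsection{The Field Analysis}\label{s:field}

On each $\F_{p^n}$ an automorphism $\sigma$ equals some $\varphi^k$. We choose $n$ so that $k$ is large while $k/n$ is small. The first condition gives a non-degenerate $\F_p$-bilinear form in large dimension. The second lets Weil's Bound find dual families for this form inside $\F_{p^n}$, where the form is defined from $\sigma$ by a formula independent of $k$.

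Several ingredients have earlier sources. Duret \cite{Du} obtained the independence property in pseudofinite fields from rational points on curves, and Kaplan, Scanlon and Wagner \cite{KSW} related it to Artin--Schreier extensions. Zou \cite{Zou} showed that ultraproducts of the $(\F_{p^n},\varphi^k)$ with $n$ much larger than $k$ are wild, but there the quantifiers range over a pseudofinite field. Our form is the pairing of Elkies and Poonen between the kernels of an additive polynomial and its adjoint \cite{Poo}. Galois groups like the one in Step \ref{st:monodromy} were computed by Abhyankar \cite{Ab}.

\begin{proposition}\label{p:IP}
Let $\K$ be any field containing $\Omega$, and $\sigma$ be an automorphism of $\K$ whose restriction to $\Omega$ is not an integer power of $\varphi$. Then, possibly after replacing $\sigma$ by $\sigma^{-1}$, the formula
\[\psi(x;y):\qquad \exists u\ \bigl(u^p-u=xy\ \wedge\ (\sigma(u)-u)^p+x^p\sigma(y)=0\bigr)\]
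has the independence property in $(\K;+,\cdot,\sigma)$.
\end{proposition}
\begin{proof}\leavevmode
\begin{step}\label{st:dirichlet}
For every integer $A\geq1$ there are integers $n$ and $k$ with $A\leq|k|\leq n/A$ such that $\sigma=\varphi^k$ on $\F_{p^{pn}}$.
\end{step}
\begin{proofstep}
Choose a multiple $n_0$ of $p$ such that on $\F_{p^{n_0}}$, the map $\sigma$ differs from each $\varphi^j$ with $|j|<A$. Let $N=n_0\cdot(pA)!$ and write $\sigma=\varphi^e$ on $\F_{p^N}$. By Dirichlet's approximation theorem there are integers $c$ and $d$ with $1\leq d\leq pA$ and
\[\left|\frac{de}{N}-c\right|\leq\frac1{pA}.\]
Now $N/d$ is a multiple of $n_0$. Write it as $pn$ and let $k=e-cpn$. Then $\sigma=\varphi^k$ on $\F_{p^{pn}}$, and $|k|=pn\,|de/N-c|\leq n/A$. Since this field contains $\F_{p^{n_0}}$, we have $|k|\geq A$.
\end{proofstep}

Up to inverting $\sigma$, we may assume that $k$ can be taken positive for arbitrarily large $A$, and therefore for all $A$. The next three steps do not involve $\sigma$.

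\begin{notation}
Let $k\geq2$, $Q=p^k$, and $t$ be transcendental over $\Omega$. Set:
\[L(X)=X^Q+X^p+tX,\qquad L^*(Y)=tY^Q+Y^{Q/p}+Y,\]
\[B(X,Y)=XY^{Q/p}+\sum_{i=0}^{k-1}(XY)^{p^i}.\]
Both $L$ and $L^*$ are additive and separable. Their sets of roots $\Lambda$ and $\Lambda^*$ are therefore $\F_p$-vector spaces of dimension $k$. Notice that $B$ is bi-additive and does not involve $t$.
\end{notation}

\begin{step}\label{st:pairing}
$B$ induces a Galois-invariant, perfect pairing $\Lambda\times\Lambda^*\to\F_p$.
\end{step}
\begin{proofstep}
One has
\[B^p-B=X^pY^Q-XY^{Q/p}+X^QY^Q-XY=Y^QL(X)-XL^*(Y),\]
so $B$ maps $\Lambda\times\Lambda^*$ to $\F_p$. Invariance holds because $B$ has its coefficients in $\F_p$. For $y\neq0$, the polynomial $B(X,y)$ has degree $Q/p$, so it cannot vanish at all $Q$ points of $\Lambda$.
\end{proofstep}

\begin{step}\label{st:monodromy}
The Galois group $\Gamma\leq\GL(\Lambda)$ of $L$ over $\Omega(t)$ contains $\SL(\Lambda)$.
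\end{step}
\begin{proofstep}
Let $I\leq\Gamma$ be the Galois group over $\Omega((t))$, and normalise the valuation by $v(t)=1$. The roots of $L$ are integral, and the residue map $\Lambda\to\Omega$ is additive and $I$-invariant. Since $L$ reduces to $(X^{Q/p}+X)^p$, the kernel $\Lambda_0$ of this map has order $p$. Thus $I$ normalises $\Lambda_0$ and centralises $\Lambda/\Lambda_0$.

Let $x\in\Lambda\setminus\Lambda_0$ have residue $c$, and let $\varepsilon=x-c$. Then $\varepsilon^Q+\varepsilon^p=-tx$ and $v(\varepsilon)>0$, so $v(\varepsilon)=1/p$. Hence the $I$-orbit of $x$ has at least $p$ elements. The subgroup $I_0=C_I(\Lambda_0)$ has index less than $p$ in $I$, so it does not fix $x$.

Elements of $I_0$ have the form $1+f$ with $f\in\Hom(\Lambda/\Lambda_0,\Lambda_0)$. The maps $f$ which occur form an $\F_p$-subspace of the dual of $\Lambda/\Lambda_0$, and we have just seen that their common kernel is trivial. So they all occur, and $\Gamma$ contains every transvection with centre $\Lambda_0$.

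Finally $L(X)/X=X^{Q-1}+X^{p-1}+t$ is irreducible over $\Omega(t)$. Hence $\Gamma$ is transitive on $\Lambda\setminus\{0\}$, and contains all transvections.
\end{proofstep}

\begin{step}\label{st:weil}
Let $1\leq m<k$ and let $q\geq Q^{14m}$ be a power of $p$. There are $a_1,\dots,a_m,b_1,\dots,b_m\in\F_q$ with $B(a_i,b_j)=\delta_{ij}$.
\end{step}
\begin{proofstep}
Let $Z$ be the set of $(\bar x,\bar y)\in\Lambda^m\times(\Lambda^*)^m$ with $B(x_i,y_j)=\delta_{ij}$. By Step \ref{st:pairing}, such a tuple amounts to $m$ independent vectors of $\Lambda$ together with a complement to their span. As $m<k$, the group $\SL(\Lambda)$ is transitive on $Z$. By Step \ref{st:monodromy}, $Z$ is a single Galois orbit over $\Omega(t)$, and also over $\F_q(t)$.

Fix $(\bar x,\bar y)\in Z$ and let $E=\F_q(t,\bar x,\bar y)$. Then
\[[E:\F_q(t)]=[E\Omega:\Omega(t)]=|Z|\leq Q^{2m},\]
so $\F_q$ is the full constant field of $E$. The locus of $(t,\bar x,\bar y)$ is an irreducible component of the affine variety given by the equations $L(X_i)=L^*(Y_j)=0$, because this variety has finite fibres over the $t$-line. By B\'ezout's inequality it is a curve of degree $D\leq(Q(Q+1))^m\leq Q^{3m}$. The genus $g$ of $E$ therefore satisfies $2g\leq(D-1)(D-2)\leq Q^{6m}$.

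By Weil's Bound, $E$ has more than $\sqrt q\,(\sqrt q-Q^{6m})>2Q^{2m}$ places of degree $1$. At most $2Q^{2m}$ places are zeros or poles of $t$. At any other place of degree $1$, the $x_i$ and $y_j$ are integral, and their residues are as required.
\end{proofstep}

\begin{step}
$\psi$ has the independence property.
\end{step}
\begin{proofstep}
Given $m\geq 1$, take $n$ and $k>0$ from Step \ref{st:dirichlet} with $A=14m$. Let $Q=p^k$ and $q=p^n$, so that Step \ref{st:weil} applies.

Let $a,b\in\F_q$. The equation $u^p-u=ab$ has all its $p$ roots in $\F_{q^p}\subseteq\K$, where $\sigma=\varphi^k$. Each root satisfies $\sigma(u)-u=\sum_{i<k}(ab)^{p^i}$, and consequently
\[(\sigma(u)-u)^p+a^p\sigma(b)=B(a,b)^p.\]
So $\psi(a;b)$ holds in $\K$ if and only if $B(a,b)=0$. For $J\subseteq\{1,\dots,m\}$ let $b_J=\sum_{j\notin J}b_j$. Then $\psi(a_i;b_J)$ holds if and only if $i\in J$.
\end{proofstep}
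This establishes the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:field}]
The field $\K$ is algebraically closed, and no formula of a stable structure has the independence property. By Proposition \ref{p:IP}, a definable automorphism $\sigma$ agrees on $\Omega$ with some $\varphi^k$. Then $\sigma\varphi^{-k}$ has infinite fixed field, so it is the identity.
\end{proof}

For algebraically closed $\K$ of characteristic $p$, stability is enough. Indeed by \cite[Corollary 5.7]{Mi}, $\K$ then has finite degree over the fixed field of $\sigma\varphi^{-k}$, and this degree is $1$ by the Artin--Schreier theorem.

From now on the ambient structure has finite Morley rank.

\subsection{The Linear Analysis}\label{s:linear}

\begin{proof}[Proof of Theorem \ref{t:linear}]
Let $H$ be a connected, perfect, linear algebraic group and $G\leq H$ be definable and dense. As $G^\circ$ is dense too, we may suppose $G$ connected.

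\begin{step}\label{st:semisimple}
If $H$ is semisimple, then $G=H$.
\end{step}
\begin{proofstep}
Since $H$ is perfect, it is enough to show that $G$ covers $H/Z(H)$. So suppose $Z(H)=1$ and $H\neq1$. The closure of an abelian normal subgroup of $G$ is abelian and normal in $H$, hence trivial. The socle of $G$ therefore provides an infinite, definable, simple, normal subgroup $L$. By Poizat's Theorem and Theorem \ref{t:field}, $L$ is constructible, hence closed. By density it is normal in $H$, and induction on the dimension gives $G/L=H/L$.
\end{proofstep}

\begin{step}
$G$ contains a maximal torus $\Theta$ of $H$.
\end{step}
\begin{proofstep}
Let $U$ be the unipotent radical of $H$. Then $H/U$ is semisimple, so $G$ covers it by Step \ref{st:semisimple}. By Wagner's Torus Theorem and Lemma \ref{l:lift}, a maximal torus $T$ of $H/U$ lifts to a definable, divisible, abelian $\Theta\leq G$. The unipotent parts of the elements of $\Theta$ form a divisible group of bounded exponent, so they are trivial. Hence the Zariski closure of $\Theta$ is diagonalisable, and maps injectively into $T$. As $\Theta$ already covers $T$, it is closed.
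\end{proofstep}

The $G$-conjugates of $\Theta$ generate a closed, connected subgroup $H_1\leq G$, which is normal in $H$ by density. The quotient $H/H_1$ contains no non-trivial torus, so it is unipotent. It is also perfect, and therefore $H=H_1=G$. For the last claim of the theorem, take for $H$ the Zariski closure of the given subgroup.
\end{proof}

Applying Theorem \ref{t:linear} to its graph, we see that a definable representation of a connected, perfect, linear algebraic group on $\K^n$ is constructible. It is thus rational, once scalar multiplication has been twisted by a power of $\varphi$.

\subsection{The Irreducible Analysis}\label{s:irreducible}

\begin{proof}[Proof of Theorem \ref{t:irreducible}]
The hypotheses make $V$ irreducible. Assume that we are not in the second case.

\begin{step}
The action is definably linear.
\end{step}
\begin{proofstep}
If $R^\circ(G)\neq1$, this is one of the Linearisation Theorems. Otherwise $G$ has an algebraic component $L$, and $G=L\cdot C_G(L)$. The field of $L$ has characteristic $p$, because no $p$-torus acts faithfully on $V$ \cite[Lemma 2]{BD16}. Also $C_V(L)=0$ by irreducibility.

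Let $X$ be a minimal non-zero definable $L$-submodule of $V$. It is irreducible, so it is an $L$-vector space of finite dimension over a definable field $\K$. Moreover $V$ is a finite sum of translates $cX$ with $c\in C_G(L)$. Hence the ring $A$ generated by $L$ in $\End(V)$ embeds into $\End_\K(X)$ by restriction. There it is definable, by Zilber's Indecomposability Theorem, and it acts definably on $V$.

For $x\in X\setminus\{0\}$ we have $Ax=X$ by minimality. So $X$ is a simple $A$-module, and the division ring $\End_A(X)$ is definable, its elements being determined by their values at $x$. It contains $\K$, so it equals $\K$. By Jacobson's density theorem $A\simeq\End_\K(X)$. The centre of $A$ is thus a copy of $\K$ acting definably on $V$, and it commutes with both $L$ and $C_G(L)$.
\end{proofstep}

\begin{step}
$G'$ is closed and $G=G'\ast Z(G)$.
\end{step}
\begin{proofstep}
The Zariski closure $H$ of $G$ in $\GL(V)$ is connected and irreducible on $V$, hence reductive. So $H=H'\cdot Z(H)$, with $H'$ semisimple and $Z(H)$ scalar. The definable group $G'$ is dense in $H'$, and equals it by Theorem \ref{t:linear}. Hence $G=G'\cdot(G\cap Z(H))$.
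\end{proofstep}
We are therefore in the first case.
\end{proof}

\subsection{The Reducible Analysis}\label{s:modules}

A torus of $G$ gives coordinates on the part of $V$ where it has non-zero weights, but says nothing about its own centraliser in $V$. We shall therefore work with the positive weights only, and recover the whole action from the big cell of $G$. Weights are controlled through the base $p$ digits of characters of $\F_q^\times$, a device familiar from generic cohomology \cite{CPSK}.

\subsubsection{Signs}

Here $\K$ is algebraically closed of characteristic $p$, and nothing needs to be definable. We write $\W(F)$ for the ring of Witt vectors of a perfect field $F$, and $[x]$ for the Teichm\"uller representative of $x$; see \cite[Chapter II]{Se}.

Let $M$ be an abelian group of exponent a power of $p$ on which $\K^\times$ acts. For $q=p^n$, the group $M\otimes_{\Z_p}\W(\F_q)$ is the direct sum of eigenspaces on which $t\in\F_q^\times$ acts as $[t]^e$, with $e\in\Z/(q-1)\Z$. Call the $e$ which occur the \emph{$q$-weights} of $M$. Their set is stable under multiplication by $p$.

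\begin{definition}
$M$ is \emph{positive} if there is $c$ such that, for all $q$, every $q$-weight is a non-empty sum of at most $c$ powers of $p$. It is \emph{negative} if this holds for the opposites of the $q$-weights, and \emph{neutral} if $\K^\times$ acts trivially. These are the three \emph{signs} $+,-,0$.

A \emph{signed series} of a group acted on by $\K^\times$ is a finite, invariant, central series each factor of which has a sign. The group has sign $\epsilon$ if it has such a series with all factors of sign $\epsilon$.
\end{definition}

For instance let $\K(a)$ be $\K_+$ with $t$ acting as $t^a$. Its $q$-weights are the $ap^j$, so it has the sign of the integer $a$.

\begin{proposition}\label{p:signs}\leavevmode
\begin{enumerate}
\item[(i)] Abelian groups of a given sign are closed under invariant subgroups, quotients, abelian extensions, and tensor products over $\Z$. Groups of sign $0$ are centralised by $\K^\times$. A group with two different signs is trivial.
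\item[(ii)] An abelian group $M$ with a signed series is a direct sum $M_-\oplus M_0\oplus M_+$ of subgroups of the indicated signs. The projections are induced by elements of $\Z[\K^\times]$, and equivariant homomorphisms respect the decomposition.
\item[(iii)] A group $P$ with a signed series is a product $P_-P_0P_+$ of invariant subgroups of the indicated signs.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The $q$-weights of an extension are those of its two factors, and $q$-weights add in a tensor product. If $\K^\times$ centralises both a central subgroup $A\leq P$ of bounded exponent and $P/A$, then for $x\in P$ the map $t\mapsto[x,t]$ is a homomorphism to $A$. It is trivial by divisibility. This gives the first two claims. By Lemma \ref{l:digits}(i), abelian groups of different signs have no $q$-weight in common once $q$ is large. So a group with two signs is nilpotent with trivial abelianisation, hence trivial.

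(ii) For large $q$, the $q$-weights of the factors fall into three disjoint sets according to sign, each stable under multiplication by $p$. The corresponding idempotents of $\Z_p[\F_q^\times]$ give the projections. The last claim follows from (i).

(iii) Argue by induction on the length of the series, and let $A$ be its last non-trivial term. Since $A$ is central, it can be absorbed into the factor of its own sign. So it suffices to show that an invariant subgroup $Y/A$ of sign $\epsilon$ is covered by an invariant subgroup of sign $\epsilon$.

The abelian group $Y/AY'$ has sign $\epsilon$. For $j\geq2$, the lower central factors $\gamma_j(Y)/\gamma_{j+1}(Y)$ are quotients of its tensor powers, so they have sign $\epsilon$ as well. By (ii), $(Y/Y')_\epsilon$ covers $Y/AY'$. Its preimage in $Y$ is the subgroup we want.
\end{proof}

\subsubsection{Identification}

\begin{proof}[Proof of Theorem \ref{t:modules}]
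The hypotheses go up to elementary extensions and the conclusion comes down, so we take the structure to be $\aleph_1$-saturated.

\begin{notation}
Fix a definable series of $V$ with trivial or irreducible factors, and let $N$ be the subgroup of $G$ centralising all factors. It is definable, normal, nilpotent, and of exponent a power of $p$. Fix also a definable, $G$-invariant, central series of $N$ with trivial or irreducible factors.
\end{notation}

\begin{step}\label{st:types}
$G/N=S_1\times\dots\times S_r$, where $S_i$ is a semisimple algebraic group over a definable field $\K_i$ of characteristic $p$, and no two $\K_i$ are definably isomorphic. Every irreducible $G$-module $X$ of exponent $p$ is definably a rational module for exactly one quotient $S_i$. We then say that $X$ has \emph{type} $i$.
\end{step}
\begin{proofstep}
By the hypotheses on $G$ and Theorem \ref{t:irreducible}, any such $X$ is a vector space over a definable field $\K_X$, and $G$ acts through a closed, semisimple subgroup $S_X\leq\GL(X)$.

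Sort the irreducible factors of $V$ by the definable isomorphism types $\K_1,\dots,\K_r$ of their fields. Let $S_i$ be the group induced by $G$ on the direct sum of the factors in the $i$-th class. It is closed by Theorem \ref{t:linear}, and semisimple because its projections are. Now $G/N$ is a subdirect product of the $S_i$. Two of these have no definably isomorphic simple quotients, since a simple algebraic group determines its field. By Goursat's lemma, $G/N$ is the full product.

For general $X$, the image of $N$ is a nilpotent normal $p$-subgroup of $S_X$, hence trivial. If $S_i$ acts non-trivially, its image is a perfect normal subgroup of $S_X$, so $\K_X\simeq\K_i$ definably. This happens for exactly one $i$, and the last paragraph of \S\ref{s:linear} applies.
\end{proofstep}

\begin{notation}
In each $S_i$ choose a maximal torus, a system of positive roots, and a cocharacter which is positive on all positive roots. By Lemma \ref{l:lift}(i), lift the product of the tori to a definable $\Theta\leq G$. The cocharacters lift to definable homomorphisms $\lambda_i\colon\K_i^\times\to\Theta$. Let $G_i$ be the normal closure of the image of $\lambda_i$.
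\end{notation}

The group $G_i$ is definable, connected, and covers $S_i$. So $G/(G_1\cdots G_r)$ is both nilpotent and perfect, and $G=G_1\cdots G_r$.

By Step \ref{st:types}, any $G$-module $Y$ of exponent a power of $p$ has a signed series for $\lambda_i$. On a factor of type $i$, $\lambda_i$ acts non-trivially with determinant $1$, so it has a positive weight. On the other factors it acts trivially. By Proposition \ref{p:signs}:
\begin{equation}\label{e:star}
\text{if $Y_+=0$ for $\lambda_i$, then $G_i$ centralises $Y$.}\tag{$*$}
\end{equation}

\begin{step}\label{st:onefield}
We may suppose that $r=1$ and that $V_+$ generates $V$ as a $G$-module.
\end{step}
\begin{proofstep}
Let $i\neq j$. We first claim that $G=C_G(\lambda_i)\,C_G(\lambda_j)$. This is clear modulo $N$, and we descend along the series of $N$. At each stage centralisers lift by Lemma \ref{l:lift}(ii). The new factor is normal and centralised by $\lambda_i$ or by $\lambda_j$, so it is absorbed into one of the two terms. This proves the claim.

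Let $V_+$ be the positive part of $V$ for $\lambda_i$. It is definable and connected, being a definable quotient of $V=[V,G]$. Let $V^{(i)}$ be the $G$-submodule it generates, which is definable. Only factors of type $i$ contribute to $V_+$, so $V_+$ is neutral for $\lambda_j$. By the claim, each conjugate of $\lambda_j$ is a conjugate under $C_G(\lambda_i)$, and this group normalises $V_+$. Hence $G_j$ centralises $V_+$, and also $V^{(i)}$.

By \eqref{e:star}, $G$ centralises $V/\sum_iV^{(i)}$, so $V=\sum_iV^{(i)}$. The intersection of $V^{(i)}$ with the sum of the other terms is centralised by all $G_j$, so it is trivial. By faithfulness the product of the $G_i$ is direct too. Each pair $(G_i,V^{(i)})$ satisfies the hypotheses and involves only the field $\K_i$, so we may treat these pairs separately.
\end{proofstep}

We drop the index $i$. Let $e_+\colon V\to V_+$ be the projection.

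\begin{step}\label{st:witt}
$V_+=\bigoplus_aV_a$, over finitely many positive integers $a$ prime to $p$, where $V_a$ is definably a $\W(\K)$-module of finite length on which $\lambda(t)$ acts as $[t^a]$. The projections $e_a\colon V\to V_a$ come from $\Z[\K^\times]$.
\end{step}
\begin{proofstep}
By Step \ref{st:types}, $V_+$ has a finite series with factors $\K(a)$, $a>0$. As $\K(pa)\simeq\K(a)$, we may take each $a$ prime to $p$. The annihilators in $\Z[\K^\times]$ of these modules are then distinct maximal ideals, and a product of their powers kills $V_+$. The Chinese Remainder Theorem gives the decomposition and the projections.

The image $A$ of $\Z[\K^\times]$ in $\End(V_a)$ is a commutative local ring, with nilpotent maximal ideal and perfect residue field $\K$. By \cite[II, \S\S4--5]{Se} there is a homomorphism $\W(\K)\to A$ inducing the identity on $\K$. It sends $[x]$ to the unique lift of $x$ which has $p^k$-th roots for all $k$. So it sends $[t^a]$ to $\lambda(t)$. Modulo $p^m$, every Witt vector is a sum $\sum_{i<m}p^i[x_i]$. Hence the action factors through a definable action of a ring of truncated Witt vectors.
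\end{proofstep}

Writing each $V_a$ as a direct sum of cyclic modules, we identify $V_+$ definably with a product of groups of truncated Witt vectors. This is an affine algebraic group. Any map $V_a\to V_b$ which is $\varphi^j$-semilinear over $\W(\K)$ is constructible. In particular $C_G(\lambda)$, which acts linearly on each $V_a$, acts on $V_+$ by constructible maps.

\begin{step}\label{st:semilinear}
Let $\K^\times$ act on $\End(V)$ by conjugation through $\lambda$. If a definable endomorphism $f$ lies in a positive or negative subgroup $M\leq\End(V)$, then $e_+f$ is constructible on $V_+$.
\end{step}
\begin{proofstep}
It is enough to treat $s=e_bfe_a\in\Hom(V_a,V_b)$. For $q=p^n$, the ring $\W(\F_q)\otimes_{\Z_p}\W(\F_q)$ is a product of copies of $\W(\F_q)$ indexed by the Galois group $\Z/n\Z$. So there is a unique decomposition
\[s=\sum_{j\in\Z/n\Z}s_j,\qquad s_jw=\varphi^j(w)s_j\quad\text{for all } w\in\W(\F_q).\]
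Each $s_j$ is a finite sum of terms $wsw'$ with $w,w'\in\W(\F_q)$, hence is definable. For $t\in\F_q^\times$,
\[\lambda(t)s_j\lambda(t)^{-1}=[t]^{b-ap^j}s_j.\]
Conjugation by $\lambda$ commutes with scalar multiplication on both sides of $\Hom(V_a,V_b)$. So $s_j$ lies in a sum of equivariant images of $M\otimes_{\Z_p}\W(\F_q)$, namely those under the maps $m\otimes w\mapsto we_bme_aw'$. If $s_j\neq0$, it follows that $b-ap^j$ is a $q$-weight of $M$.

By Lemma \ref{l:digits}(ii) there is $d$ such that $s=\sum_{|j|\leq d}s_j$ for all large $n$. Fix such an $n>2d$. By uniqueness, the maps $s_j$ do not change when $n$ is replaced by a multiple. Therefore the definable subgroup
\[\{t\in\K^\times: s_j[t]=[t^{p^j}]s_j\}\]
contains $\Omega^\times$. By Wagner's Torus Theorem it is $\K^\times$. So $s_j$ is $\varphi^j$-semilinear over $\W(\K)$, and $s$ is constructible.
\end{proofstep}

\begin{step}\label{st:cell}
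There is a definable generic set $C\subseteq G$ such that $e_+g$ is constructible on $V_+$ for every $g\in C$.
\end{step}
\begin{proofstep}
Let $U$ and $U^-$ be the subgroups of $S=G/N$ generated by the positive and by the negative root groups. Let $P$ and $P^-$ be their preimages in $G$. Then $C=P^-P\,\Theta$ is the preimage of the big cell, so it is generic.

Filter $U$, and each irreducible factor of $N$, by the weights of $\lambda$. Since $U$ raises weights, this yields a signed series of $P$. In the same way $P$ centralises the factors of a finite series of $V$. Both statements hold for $P^-$ too. Decompose $P$ and $P^-$ by Proposition \ref{p:signs}(iii). As $U^-$ is negative, the subgroups $(P^-)_0$ and $(P^-)_+$ lie in $N\leq P$. So any $g\in C$ can be written
\[g=x\,y_-\,y_0\,y_+\,\theta,\qquad x\in(P^-)_-,\quad y_\epsilon\in P_\epsilon,\quad\theta\in\Theta.\]

Let $Y$ be one of $(P^-)_-$, $P_-$, $P_+$, and let $I\leq\End(V)$ be spanned by the $y-1$ with $y\in Y$. Then $I$ is a nilpotent ring, and $I^j/I^{j+1}$ is an equivariant quotient of $(Y/Y')^{\otimes j}$. Hence $I$ has the sign of $Y$. It follows that $y_+-1$ lies in a positive subgroup of $\End(V)$, and $xy_--1$ in a negative one.

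Since a tensor product of positive groups is positive, $y_+$ maps $V_+$ into itself. It does so constructibly by Step \ref{st:semilinear}. The same holds for $y_0$ and $\theta$, which centralise $\lambda$. Finally $e_+xy_-$ is constructible on $V_+$, again by Step \ref{st:semilinear}. The map $e_+g$ is the composite of these.
\end{proofstep}

\begin{step}\label{st:constructible}
$V$ is definably isomorphic to an affine algebraic group on which each element of $G$ acts constructibly.
\end{step}
\begin{proofstep}
By Step \ref{st:onefield} there are $g_1,\dots,g_k\in G$ such that
\[\alpha\colon V_+^k\to V,\qquad(v_i)\mapsto\textstyle\sum_ig_iv_i\]
is onto. The submodule $\bigcap_{h\in G}\ker(e_+h)$ has no positive part, so by \eqref{e:star} it lies in $C_V(G)=0$. By the descending chain condition there are $h_1,\dots,h_l\in G$ such that
\[\beta\colon V\to V_+^l,\qquad v\mapsto(e_+h_jv)_j\]
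is injective. As $G$ is connected, the set $C_1$ of those $g$ with $h_jgg_i\in C$ for all $i,j$ is generic. For $g\in C_1$, the map $\beta g\alpha$ is constructible by Step \ref{st:cell}. Its image $\beta(V)$ is therefore a closed subgroup of $V_+^l$, with which we identify $V$.

For $g,g'\in C_1$, the graph of $g'g^{-1}$ is the constructible set $\{(\beta g\alpha(z),\beta g'\alpha(z)):z\in V_+^k\}$. By genericity every element of $G$ has this form.
\end{proofstep}

\begin{step}
$V\rtimes G$ is algebraic.
\end{step}
\begin{proofstep}
Let $\mathcal O$ be the ring of functions $V\to\K$ some $p^k$-th power of which is regular. Let $V\rtimes G$ act on $V$ by affine maps. By Step \ref{st:constructible} it preserves $\mathcal O$. Now $\mathcal O$ is the union of a countable chain of finite-dimensional subspaces. The translates of the coordinate functions under $V\rtimes G$ form a definable family, so by saturation they lie in one of these subspaces.

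Their span is a finite-dimensional, definable, faithful representation of $V\rtimes G$. Both $G$ and $V\rtimes G$ are connected and perfect, so their images are closed by Theorem \ref{t:linear}. The image of $V$ is then generated by the irreducible constructible sets $\{gv-v:g\in G\}$, and is closed as well.
\end{proofstep}
Theorem \ref{t:modules} follows.
\end{proof}

\end{document}
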